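# Anticanonical divisors of Fano 4-folds and fundamental divisors of Fano manifolds of index n − 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a general anticanonical divisor of a smooth Fano or weak Fano 4-fold has only ordinary double points. We also show that a general fundamental divisor of a Fano manifold of dimension $n\ge5$ and index $n-3$ is smooth.

## 0. Introduction

Let $X$ be a Fano manifold of dimension $n$ over $\mathbb C$. Its index is the largest integer $r$ such that $-K_X\sim rH$ for some divisor $H$. The members of $|H|$ are then called fundamental divisors.

**Definition 0.1.** Let $D=\{f=0\}$ be a divisor in a smooth variety. A point $p$ is a *singular point* of $D$ if $f\in\mathfrak m_p^2$. It is an *ordinary double point* if, in addition, the Hessian of $f$ at $p$ is nondegenerate.

**Problem.** Is a general fundamental divisor of $X$ smooth? If not, which singularities can it have?

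Bertini's theorem does not decide this, because $|H|$ can have base points. For $r\ge n-2$ a general fundamental divisor is smooth, by work of Kobayashi–Ochiai and Fujita (see [Fuj]), Shokurov [Sh] and Mella [Me]. Mukai's classification [Muk] starts from this fact. The next case is $r=n-3$, which includes Fano 4-folds of index one. There the following is known.

**Theorem 0.2** (Kawamata, Höring–Voisin, Floris, Heuberger, Liu). *Let $X$ be a Fano manifold of dimension $n\ge4$ with $-K_X\sim(n-3)H$ for a divisor $H$.*

1. *We have $h^0(X,H)\ge n-2$* ([Li]).
2. *A general member of $|H|$ has canonical singularities* ([Ka], [Fl]).
3. *If $n=4$, these singularities are isolated* ([HV]) *and terminal* ([He]).

Höring and Voisin found a Fano 4-fold all of whose anticanonical divisors are singular. Höring and Secci [HS] study this phenomenon when the base locus is a normal surface. Two questions remain: whether anything worse than an ordinary double point occurs for $n=4$, and whether singularities occur at all for $n\ge5$. We answer both.

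**Main Theorem 1.** *Let $X$ be a smooth projective 4-fold such that $-K_X$ is nef and big. Then $|-K_X|\neq\emptyset$, and a general member has at most ordinary double points.*

**Main Theorem 2.** *Let $X$ be a Fano manifold of dimension $n\ge5$ with $-K_X\sim(n-3)H$ for a divisor $H$. Then a general member of $|H|$ is smooth. More precisely, let $D_1,\dots,D_{n-3}\in|H|$ be general. Then $D_1\cap\dots\cap D_j$ is a Fano manifold for $j\le n-4$, and $D_1\cap\dots\cap D_{n-3}$ is a Calabi–Yau 3-fold with at most ordinary double points.*

Both theorems follow from two opposite bounds on the log canonical threshold of the base ideal.

The lower bound comes from lifting sections from a minimal log canonical center. This is the method of [Am], [Me] and [Ka], and the work on 4-folds cited above uses bounds of the same kind.

The upper bound is a Bertini theorem: if a general member of a linear system is singular, then the threshold is at most $n/2$, and in the case of equality all its singularities are ordinary double points. It is related to Kollár's Bertini theorems [Ko, §4]. It also parallels the bound $n/2$ for the minimal exponent of a singular hypersurface, through Mustață's description [Mus] of the threshold of an ideal as a minimal exponent. Our proof is elementary.

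Section 1 contains the Bertini theorem and Section 2 the lower bound. Together they bound the dimension of the singular locus for every index (Corollary 2.4). Sections 3 and 4 prove the two main theorems. Section 5 shows by examples that they are sharp.

**Notation.** All varieties are quasi-projective over $\mathbb C$. We follow [KM] for singularities of pairs.

- $\sim$ and $\sim_{\mathbb Q}$: linear and $\mathbb Q$-linear equivalence.
- $\operatorname{Bs}$: the base locus of a linear system.
- $A_X(E)$: the log discrepancy of a prime divisor $E$ over $X$.
- $(X,\Delta+\mathfrak a^c)$ is *lc* if $A_X(E)\ge\operatorname{ord}_E\Delta+c\operatorname{ord}_E\mathfrak a$ for all $E$. Here $\mathfrak a$ is a nonzero ideal sheaf.
- $\operatorname{lct}(\mathfrak a)$, for $X$ klt: the supremum of those $c$ for which $(X,\mathfrak a^c)$ is lc. It is $\infty$ if $\mathfrak a=\mathcal O_X$, and a positive rational number otherwise.

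## 1. A Bertini theorem for linear systems with base points

In this section $L$ is a line bundle on a variety $X$, and $V\subset H^0(X,L)$ is a nonzero finite-dimensional subspace with base ideal $\mathfrak b$. We prove the following.

**Theorem 1.1.** *Assume that $X$ is smooth of dimension $n$. Let $D$ be the divisor of a general element of $V$.*

1. *If $D$ is singular, then $\dim\operatorname{Sing}D\le n-2\operatorname{lct}(\mathfrak b)$. In particular, $D$ is smooth if $\operatorname{lct}(\mathfrak b)>n/2$.*
2. *If $\operatorname{lct}(\mathfrak b)=n/2$, then $D$ has at most ordinary double points.*

We first record three standard facts.

**Lemma 1.2.**

1. *Let $X$ be klt and $c=\operatorname{lct}(\mathfrak b)<\infty$. Let $D_1,\dots,D_k$ be the divisors of general elements of $V$. Let $t\in(0,1]$ be rational with $kt\le c$, and put $\Delta=t\sum D_i$. Then $(X,\Delta+\mathfrak b^{c-kt})$ is lc. If $kt=c$, then $(X,\Delta)$ has a minimal lc center contained in $\operatorname{Bs}V$.*
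2. *Let $X$ be smooth, $Y$ a smooth prime divisor, $\Delta\ge0$ and $t>0$. If $(X,Y+\Delta+\mathfrak a^t)$ is lc, then $\mathfrak a\mathcal O_Y\ne0$ and $(Y,\Delta|_Y+(\mathfrak a\mathcal O_Y)^t)$ is lc.*
3. *Let $E\to S$ be a smooth morphism of smooth varieties with general fiber $P$. If $(E,\mathfrak a^t)$ is lc, then so is $(P,(\mathfrak a\mathcal O_P)^t)$.*

*Proof.* (1) Let $\mu:\tilde X\to X$ be a log resolution with $\mathfrak b\mathcal O_{\tilde X}=\mathcal O(-F)$. Then $\mu^*D_i=F+M_i$, where the $M_i$ are general members of a free linear system. So $\sum M_i$ is reduced and has no component in common with $F$ or the exceptional divisor, and the union of all these divisors has simple normal crossings. The pair in question pulls back to
$$\Big(\tilde X,\ cF-K_{\tilde X/X}+t\sum M_i\Big),$$
whose coefficients are at most 1. By the definition of $c$, some component of $F$ has coefficient exactly 1. If $kt=c$, its image is an lc center of $(X,\Delta)$ inside $\operatorname{Bs}V$, and this center contains a minimal one.

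(2) This is the easy direction of adjunction; see [Ko, §7].

(3) Apply generic smoothness to the strata of a log resolution. ∎

*Proof of Theorem 1.1.* We may assume that $c=\operatorname{lct}(\mathfrak b)$ is finite. Consider the closed set
$$Z=\{(p,f)\in X\times V\mid f\in\mathfrak m_p^2L\}.$$
Let $Z_0\subset Z$ be any irreducible closed subset which dominates $V$. Put $\sigma=\dim Z_0-\dim V\ge0$. Let $S$ be the closure of the image of $Z_0$ in $X$, and put $s=\dim S$. By Bertini's theorem, $S\subset\operatorname{Bs}V$.

*Step 1. The linear parts along $S$.*

We may replace $X$ by any open subset meeting $S$: the set $Z_0$ remains dominant, and $(X,\mathfrak b^c)$ remains lc. So we assume that $L$ is trivial, that $S$ is smooth, and that
$$V\otimes\mathcal O_S\longrightarrow\Omega^1_X|_S,\qquad f\longmapsto df$$
has constant rank $e$. Its image lies in the conormal bundle of $S$, so $e\le n-s$. Its kernel is a vector bundle over $S$, with fibers $V_p=V\cap\mathfrak m_p^2$ and total space $Z_S=Z\cap(S\times V)$. Since $Z_0\subset Z_S$ and $\dim Z_S=s+\dim V-e$, we get
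$$e\le s-\sigma.\tag{1.1}$$

Choose general $z_1,\dots,z_e\in V$. After shrinking $X$, their differentials are everywhere independent, and
$$Y=\{z_1=\dots=z_e=0\}$$
is a smooth irreducible variety containing $S$. The codimension of $S$ in $Y$ is $m=n-s-e$.

For each $p\in S$ we have $V=V_p\oplus\langle z_1,\dots,z_e\rangle$. So for every $f\in V$, the restriction $f|_Y$ vanishes to order at least two at every point of $S$. As $S$ is smooth,
$$\mathfrak b\mathcal O_Y\subset I_{S/Y}^2.\tag{1.2}$$

*Step 2. Proof of (1).*

We claim that
$$c\le e+\frac m2=\frac{n-s+e}{2}.\tag{1.3}$$
This is clear if $c\le e$. Suppose $c>e$. Apply Lemma 1.2(1) with $t=1$ to the divisors of $z_1,\dots,z_e$, and then apply Lemma 1.2(2) $e$ times. We obtain
$$\mathfrak b\mathcal O_Y\neq0,\qquad\big(Y,(\mathfrak b\mathcal O_Y)^{c-e}\big)\text{ is lc}.\tag{1.4}$$
In particular $m\ge1$. The exceptional divisor of the blow-up of $Y$ along $S$ has log discrepancy $m$; for $m=1$ this divisor is $S$ itself. By (1.2), $m\ge2(c-e)$, which is (1.3).

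From (1.1) and (1.3) we get $\sigma\le n-2c$. Applying this to the components of $Z$ which dominate $V$ proves (1).

*Step 3. The quadratic parts along $S$.*

Now let $c=n/2$, and suppose that (2) fails. Then we can choose $Z_0$ so that the Hessian of $f$ at $p$ is degenerate for every $(p,f)\in Z_0$.

By (1.1) and (1.3), $\sigma=0$ and $e=s$. Hence $Z_0=Z_S$, and $Z_S\to V$ is a dominant morphism of smooth varieties of the same dimension. It is therefore étale at a general point.

For $f\in V_p$, by (1.2) the quadratic part of $f|_Y$ at $p$ is a quadratic form $q_f$ on the $m$-dimensional space $T_pY/T_pS$.

**Claim 1.3.** *For general $(p,f)\in Z_S$, the form $q_f$ is nondegenerate.*

*Proof of Claim 1.3.* We may assume $m\ge1$. Then $c-e=m/2>0$, so (1.4) holds. Let $Y'\to Y$ be the blow-up along $S$, with exceptional divisor $E$. By (1.2) we can write $\mathfrak b\mathcal O_{Y'}=\mathfrak c\cdot\mathcal O_{Y'}(-2E)$ for an ideal $\mathfrak c$.

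Since $K_{Y'/Y}=(m-1)E$, (1.4) says that $(Y',E+\mathfrak c^{m/2})$ is lc. Let $P\cong\mathbb P^{m-1}$ be the fiber of $E$ over a general $p\in S$. By Lemma 1.2(2) and (3), the ideal $\mathfrak c\mathcal O_P$ is nonzero, and
$$\operatorname{lct}(\mathfrak c\mathcal O_P)\ge\frac m2>\frac{\dim P}{2}.$$
Because the $z_i$ vanish on $Y$, this ideal is the base ideal of the linear system of quadrics $\{q_f\mid f\in V_p\}$. If $m=1$, a general $q_f$ is nonzero, hence nondegenerate. If $m\ge2$, part (1) of the theorem, applied on $P$, shows that a general $q_f$ defines a smooth quadric. This proves the claim.

*Step 4. Proof of (2).*

Let $(p,f)\in Z_S$ be general, and let $B$ be the Hessian of $f$ at $p$. By (1.2), $B(T_pS,T_pY)=0$. So $B$ induces a linear map
$$\beta:T_pS\longrightarrow(T_pX/T_pY)^*,\qquad\eta\longmapsto B(\eta,\cdot),$$
between spaces of dimension $s=e$.

The bundle $Z_S$ is cut out in $S\times V$ by the equations $df(p)=0$. Therefore
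$$T_{(p,f)}Z_S=\{(\eta,g)\in T_pS\oplus V\mid B(\eta,\cdot)+dg(p)=0\}.$$
If $\beta(\eta)=0$, then $(\eta,0)$ lies in the kernel of the differential of $Z_S\to V$. This morphism is étale at $(p,f)$, so $\eta=0$. Thus $\beta$ is bijective.

Let $\xi$ be in the kernel of $B$. Since $\beta$ is surjective, $\xi\in T_pY$. Claim 1.3 then gives $\xi\in T_pS$. Since $\beta$ is injective, $\xi=0$. So $B$ is nondegenerate, contrary to the choice of $Z_0$. ∎

## 2. Log canonical thresholds of base ideals

We use the following published results.

**Theorem 2.1.** *Let $(X,\Delta)$ be a projective lc pair, where $\Delta$ is an effective $\mathbb Q$-divisor. Let $H$ be an ample Cartier divisor on $X$.*

1. ([Fu, Theorem 9.1]) *An intersection of lc centers is a union of lc centers.*
2. ([Fu, Theorem 11.1]) *If $H-(K_X+\Delta)$ is ample and $W$ is an lc center, then $H^0(X,H)\to H^0(W,H|_W)$ is surjective.*
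3. ([Fu, Theorem 9.1], [FG, Theorem 4.1]) *A minimal lc center $W$ is normal. It carries an effective $\mathbb Q$-divisor $\Delta_W$ such that $(W,\Delta_W)$ is klt and $(K_X+\Delta)|_W\sim_{\mathbb Q}K_W+\Delta_W$.*
4. ([Ka, Theorems 3.1 and 5.1], [Am]) *Assume that $(X,\Delta)$ is klt. Then $H^0(X,H)\ne0$ in each of the following cases:*
   - *(a) $\dim X\le2$ and $H-(K_X+\Delta)$ is ample;*
   - *(b) $-(K_X+\Delta)\sim_{\mathbb Q}\rho H$ with $\rho>\max\{0,\dim X-3\}$.*

In the rest of this section, $X$ is a projective klt variety of dimension $n$, and $H$ is an ample Cartier divisor with $-K_X\sim rH$. We assume $|H|\ne\emptyset$ and write $\mathfrak b$ for its base ideal.

**Proposition 2.2.** *Let $\Delta\sim_{\mathbb Q}cH$ be effective, with $c<r+1$ and $(X,\Delta)$ lc. Let $W\subset\operatorname{Bs}|H|$ be a minimal lc center of dimension $d$. Then $d\ge3$ and $c\ge r+3-d$.*

*Proof.* The divisor $H-(K_X+\Delta)\sim_{\mathbb Q}(r+1-c)H$ is ample. By Theorem 2.1(2), the restriction $H^0(X,H)\to H^0(W,H|_W)$ is surjective. It is also zero, because $W\subset\operatorname{Bs}|H|$. Hence $H^0(W,H|_W)=0$.

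By Theorem 2.1(3) there is a klt pair $(W,\Delta_W)$ with
$$-(K_W+\Delta_W)\sim_{\mathbb Q}(r-c)H|_W.$$
Theorem 2.1(4a) now gives $d\ge3$, and then Theorem 2.1(4b) gives $r-c\le d-3$. ∎

**Theorem 2.3.** *Put $\delta=\max\{2,\dim\operatorname{Bs}|H|\}$. Then $\operatorname{lct}(\mathfrak b)\ge r+3-\delta$.*

*Proof.* Suppose that $c=\operatorname{lct}(\mathfrak b)<r+3-\delta$. Then $c<r+1$. Choose an integer $k\ge c$ and put $t=c/k$. Lemma 1.2(1) gives an lc pair $(X,\Delta)$ with $\Delta\sim_{\mathbb Q}cH$, and a minimal lc center $W\subset\operatorname{Bs}|H|$. By Proposition 2.2,
$$c\ge r+3-\dim W\ge r+3-\delta,$$
a contradiction. ∎

Combining this with Theorem 1.1 gives a statement for every index.

**Corollary 2.4.** *Assume that $X$ is smooth, and let $D\in|H|$ be general. Then $D$ is smooth, or*
$$\dim\operatorname{Sing}D\le n-2(r+3-\delta).$$
*If $\dim\operatorname{Bs}|H|\le2$, then $D$ is smooth for $n\le2r+1$, and has at most ordinary double points for $n=2r+2$.*

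**Remark.** The effective nonvanishing conjecture of Ambro and Kawamata predicts that Theorem 2.1(4a) holds in every dimension. It would give $\operatorname{lct}(\mathfrak b)\ge r+1$ with no hypothesis on the base locus. We do not prove this in general, and the main theorems do not depend on it.

## 3. Proof of the main theorem 1

Let $X$ be a smooth projective 4-fold with $-K_X$ nef and big. The Kawamata–Viehweg vanishing theorem and the Riemann–Roch formula give
$$h^0(X,-K_X)=1+\frac{K_X^4}{6}+\frac{K_X^2\cdot c_2(X)}{12}.$$
By a theorem of Ou [Ou], the second Chern class of a projective manifold with nef anticanonical class is nonnegative on products of nef divisors. Since $K_X^4>0$, we get $h^0(X,-K_X)\ge2$.

The base point free theorem gives a birational morphism $\varphi:X\to X'$ with $K_X=\varphi^*K_{X'}$, where $X'$ has Gorenstein canonical singularities and $H=-K_{X'}$ is ample. We apply the following result to $X'$.

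**Theorem 3.1** ([Ka, Theorem 5.2]). *Let $X'$ be a Fano 4-fold with Gorenstein canonical singularities. Then a general member of $|-K_{X'}|$ is normal, with canonical singularities.*

A general $D'\in|H|$ is ample, hence connected. By Theorem 3.1 it is therefore a prime divisor. Since $h^0(X',H)\ge2$, the base locus of $|H|$ is a proper closed subset of $D'$, so its dimension is at most 2. Theorem 2.3 with $r=1$ shows that the base ideal $\mathfrak b'$ of $|H|$ satisfies $\operatorname{lct}(\mathfrak b')\ge2$.

The base ideal of $|-K_X|$ is $\mathfrak b=\mathfrak b'\mathcal O_X$. As $\varphi$ is crepant,
$$\operatorname{lct}(\mathfrak b)=\operatorname{lct}(\mathfrak b')\ge2=\frac{\dim X}{2}.$$
By Theorem 1.1, a general member of $|-K_X|$ has at most ordinary double points. ∎

## 4. Proof of the main theorem 2

**Proposition 4.1.** *Let $X$ be a Fano manifold of dimension $n\ge4$ with $-K_X\sim(n-3)H$. Then the base ideal $\mathfrak b$ of $|H|$ satisfies $\operatorname{lct}(\mathfrak b)\ge n-2$.*

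*Proof.* By Theorem 0.2(1), $h^0(X,H)\ge n-2$. Suppose that $c=\operatorname{lct}(\mathfrak b)<n-2$.

*Step 1. The number $c$ is an integer, and $c\le n-3$.*

Let $k\ge c$ be any integer. Let $\Delta=\frac ck\sum_{i=1}^kD_i$ with general $D_i\in|H|$. By Lemma 1.2(1), the pair $(X,\Delta)$ is lc and has a minimal lc center $W\subset\operatorname{Bs}|H|$. Put $d=\dim W$.

Proposition 2.2 with $r=n-3$ gives $d\ge3$ and $c\ge n-d$. On the other hand $\mathfrak b\subset I_W$, so blowing up the generic point of $W$ gives $c\le n-d$. Hence
$$c=\operatorname{codim}W\le n-3.$$

We may therefore take $k=c$. From now on $\Delta=D_1+\dots+D_c$, and $W\subset\operatorname{Bs}|H|$ is a minimal lc center of codimension $c$. Let $f_i$ be the section defining $D_i$, and let $T$ be the scheme $\{f_1=\dots=f_c=0\}$.

*Step 2. The scheme $T$ is reduced of pure codimension $c$, and its components are lc centers.*

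Let $T_1$ be an irreducible component of $T$. Its codimension is at most $c$, while $\operatorname{mult}_{T_1}\Delta\ge c$. Since $(X,\Delta)$ is lc, blowing up the generic point of $T_1$ shows that $T_1$ has codimension $c$ and is an lc center.

Suppose that $f_1,\dots,f_c$ do not generate the maximal ideal of $\mathcal O_{X,T_1}$. Then they lie in $(x_1,\dots,x_{c-1},x_c^2)$ for some regular parameters $x_1,\dots,x_c$. The monomial valuation with weights $(2,\dots,2,1)$ has log discrepancy $2c-1$, and its value on $\Delta$ is at least $2c$. This contradicts log canonicity.

So $T$ is generically reduced. It is a complete intersection, hence Cohen–Macaulay, and therefore reduced.

*Step 3. Conclusion.*

The Koszul complex of $f_1,\dots,f_c$ resolves $I_T$, and its $j$-th term is a direct sum of copies of $\mathcal O_X(-jH)$, for $1\le j\le c$. By Kodaira vanishing, $H^j(X,-jH)=0$ for $1\le j\le c$. It follows that $H^1(X,I_T)=0$, and that $H^0(X,I_T(H))$ is spanned by $f_1,\dots,f_c$.

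The first statement shows that $T$ is connected. The center $W$ is one of its components. If $T\ne W$, then another component meets $W$ in a nonempty proper subset of $W$. By Theorem 2.1(1) this subset contains an lc center, which contradicts the minimality of $W$.

Thus $T=W$ as schemes, and every section of $H$ vanishes on $T$. Hence
$$h^0(X,H)=h^0(X,I_T(H))\le c\le n-3,$$
a contradiction. ∎

*Proof of Main Theorem 2.* For $n\ge5$, Proposition 4.1 gives
$$\operatorname{lct}(\mathfrak b)\ge n-2>\frac n2.$$
By Theorem 1.1(1), a general $D_1\in|H|$ is smooth. It is connected because it is ample, and $-K_{D_1}\sim(n-4)H|_{D_1}$. So $D_1$ is a Fano manifold satisfying the same relation in dimension $n-1$.

Since $H^1(X,\mathcal O_X)=0$, the restriction $H^0(X,H)\to H^0(D_1,H|_{D_1})$ is surjective. So general members of $|H|$ restrict to general members on $D_1$. By induction, $D_1\cap\dots\cap D_j$ is a Fano manifold for $j\le n-4$.

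For $j=n-4$ we reach a smooth Fano 4-fold $X_4$, on which $D_{n-3}$ cuts out a general anticanonical divisor $X_3$. By Main Theorem 1, $X_3$ has at most ordinary double points. Adjunction and Kodaira vanishing show that $X_3$ is connected, that $K_{X_3}\sim0$, and that $H^1(X_3,\mathcal O_{X_3})=0$. ∎

## 5. Examples

For $k\ge2$, let $V_k$ be a general hypersurface of degree 6 in $\mathbb P(1^k,2,3)$, and let $H_k=\mathcal O(1)$. It is a Fano manifold of dimension $k$ with $-K_{V_k}\sim(k-1)H_k$. The system $|H_k|$ has a single base point $o$, and its sections $x_1,\dots,x_k$ give local coordinates there.

**Example 1.** Ordinary double points do occur. Let $X=V_{r+1}\times V_{r+1}$ and $H=H_{r+1}\boxtimes H_{r+1}$. Then $-K_X\sim rH$ and $n=2r+2$. Every section of $H$ has the form $\sum a_{ij}x_iy_j$, so a general member has an ordinary double point at $(o,o)$.

For $r=1$ this is the example of [HV]. It shows that Main Theorem 1 is sharp, and that Main Theorem 2 needs $n\ge5$. For every $r$ it shows that smoothness cannot be expected when $n=2r+2$.

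**Example 2.** Main Theorem 2 does not extend as stated to index $n-4$. The case $r=2$ of Example 1 is a Fano 6-fold of index 2 with no smooth fundamental divisor. The product $V_2\times V_2\times\mathbb P^1$ is a Fano 5-fold of index 1, and each of its anticanonical divisors is singular along the curve $\{(o,o)\}\times\mathbb P^1$.

**Example 3.** Base points occur in every dimension covered by Main Theorem 2. A general hypersurface of degree 10 in $\mathbb P(1^n,2,5)$ is a Fano $n$-fold of index $n-3$, and its fundamental system has one base point.

The base locus can also be a surface. On $V_3\times\mathbb P^1\times\mathbb P^1$, of dimension 5 and index 2, the base scheme is $\{o\}\times\mathbb P^1\times\mathbb P^1$. On $V_4\times\mathbb P^2$, of dimension 6 and index 3, it is $\{o\}\times\mathbb P^2$. In both cases $\operatorname{lct}(\mathfrak b)=n-2$, so Proposition 4.1 is sharp.

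## References

[Am] F. Ambro, *Ladders on Fano varieties*, J. Math. Sci. 94 (1999).

[Fl] E. Floris, *Fundamental divisors on Fano varieties of index $n-3$*, Geom. Dedicata 162 (2013).

[Fu] O. Fujino, *Fundamental theorems for the log minimal model program*, Publ. RIMS 47 (2011).

[FG] O. Fujino and Y. Gongyo, *On canonical bundle formulas and subadjunctions*, Michigan Math. J. 61 (2012).

[Fuj] T. Fujita, *Classification Theories of Polarized Varieties*, Cambridge Univ. Press, 1990.

[He] L. Heuberger, *Deux points de vue sur les variétés de Fano*, thesis, Université Paris 6, 2016.

[HS] A. Höring and S. A. Secci, *Fano fourfolds with large anticanonical base locus*, preprint.

[HV] A. Höring and C. Voisin, *Anticanonical divisors and curve classes on Fano manifolds*, Pure Appl. Math. Q. 7 (2011).

[Ka] Y. Kawamata, *On effective non-vanishing and base-point-freeness*, Asian J. Math. 4 (2000).

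[Ko] J. Kollár, *Singularities of pairs*, Proc. Sympos. Pure Math. 62, Part 1 (1997).

[KM] J. Kollár and S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.

[Li] J. Liu, *Second Chern class of Fano manifolds and anti-canonical geometry*, Math. Ann. 375 (2019).

[Me] M. Mella, *Existence of good divisors on Mukai varieties*, J. Algebraic Geom. 8 (1999).

[Muk] S. Mukai, *Biregular classification of Fano 3-folds and Fano manifolds of coindex 3*, Proc. Nat. Acad. Sci. USA 86 (1989).

[Mus] M. Mustață, *Bernstein–Sato polynomials for general ideals vs. principal ideals*, Proc. Amer. Math. Soc. 150 (2022).

[Ou] W. Ou, *On generic nefness of tangent sheaves*, Math. Z. 304 (2023).

[Sh] V. V. Shokurov, *Smoothness of a general anticanonical divisor on a Fano variety*, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).
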